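\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[top=30mm,right=25mm,bottom=30mm,left=25mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem*{hhthm}{Hall--Higman Theorem}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{theo}[propo]{Theorem}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\HB}{\mathbf{H}}
\newcommand{\MB}{\mathbf{M}}
\newcommand{\SB}{\mathbf{S}}
\newcommand{\TB}{\mathbf{T}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PSL}{\mathrm{PSL}}
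\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\ad}{\mathrm{ad}}

\begin{document}

\title{The Hall--Higman theorem for arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the hypothesis of $p$-solvability from the Hall--Higman theorem. For
$p\geq5$ and a ground field of any characteristic, we show that the minimal polynomial
of a $p$-element of a finite linear group with no non-scalar normal $p$-subgroup has the
largest possible degree, apart from the exception found by Hall and Higman and
exceptions caused by components from an explicit list. The main step treats all
automorphisms of $p$-power order of groups of Lie type in cross characteristic,
including the exceptional groups.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper carries the work of Tiep and Zalesski \cite{TZ1,TZ2,TZ3} on minimal
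polynomials of $p$-elements from quasisimple groups over to arbitrary finite groups.
Let $V$ be a vector space over an algebraically closed field $\FF$ of characteristic
$\ell\geq0$, and write $\deg g$ for the degree of the minimal polynomial of
$g\in\GL(V)$. We consider the following situation.

\begin{quote}
$(*)$ $G$ is a finite subgroup of $\GL(V)$, the group $O_p(G)$ consists of scalars, and
$O_\ell(G)=1$ if $\ell>0$. Further, $g\in G$ is a $p$-element of order $p^a>1$ modulo
scalars, and $h=g^{p^{a-1}}$.
\end{quote}

\noindent
Then $\deg g\leq p^a$. Our main result shows what can prevent equality.

\begin{theorema}\label{A}
Assume $(*)$ with $p\geq5$, and suppose that $\deg g<p^a$. Then $h$ fails to centralize
some $O_r(G)$ or some component of $G$, and the following statements hold.
\begin{enumerate}[\rm(I)]
\item If $h$ does not centralize $O_r(G)$, then $r=2$ and $p$ is a Fermat prime.
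\item If $h$ does not centralize a component $L$, then $S=L/Z(L)$ satisfies one of the
following.
\begin{enumerate}[\rm(a)]
\item $S$ is of Lie type in characteristic $p$ or $\ell$.
\item $S$ is an alternating group.
\item $S=\PSU_n(q)$, $n\geq3$, and $p=q+1$ is a Fermat prime.
\item $S$ is of Lie type with a cyclic Sylow $p$-subgroup $P\neq1$, and the stabilizer
of $L$ in $\lan g\ran$ acts on $S$ as a conjugate of $P$.
\item $S$ belongs to the finite set $\EC_p$.
\end{enumerate}
\end{enumerate}
\end{theorema}

Here $\EC_p$ consists of those groups of order divisible by $p$ among the sporadic
groups, $A_7$, ${}^2F_4(2)'$ and the simple groups of Lie type with exceptional Schur
multiplier. For $p=5$ we add ${}^2B_2(32)$ and ${}^2F_4(32)$. Thus $\EC_p$ is empty for
$p>71$.

The model for Theorem \ref{A} is Theorem B of \cite{HH}, which for odd primes reads as
follows.

\begin{hhthm}
Assume $(*)$ with $p=\ell>2$, and let $G$ be $p$-solvable. Then $\deg g=p^a$ unless $p$
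is a Fermat prime, and in any case $\deg g\geq(p-1)p^{a-1}$.
\end{hhthm}

The version for $\ell\neq p$ is due to Shult \cite{Sh}. To extend these results to all
finite groups is the stated aim of the project described in \cite[\S1]{TZ3}; see also
the general Hall--Higman type problem in the survey \cite[\S2]{Z3}. Components as in
(II)(a) have to be set aside, as $\SL_2(p)$ and $\SL_2(\ell^f)$ show. For the
Hall--Higman bound we obtain the following.

\begin{theorema}\label{B}
Assume $(*)$ with $p\geq5$ or $p=\ell=3$. Suppose that the simple quotient of no
component of $G$ is of Lie type in characteristic $p$ or $\ell$, or belongs to $\EC_p$.
Then
$$\deg g\geq(p-1)p^{a-1},$$
unless some component has simple quotient $\PSL_n(q)$ with $p=(q^n-1)/(q-1)$, or $A_p$,
or (only for $\ell\neq p$) $A_{p+1}$. If $\ell=p$, then $\deg g\geq(p-2)p^{a-1}$ in all
cases.
\end{theorema}

Earlier work deals mostly with quasisimple groups. For cyclic Sylow $p$-subgroups, the
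cases $\ell\in\{0,p\}$ were settled by Zalesski \cite{Z1}. For the other $\ell$ and
groups of Lie type other than $A_1$, the bound $\deg g\geq|g|-1$ is the main result of
\cite{TZ3}. Semisimple elements of classical groups are studied in \cite{DZ,TZ1}. These
papers give the Hall--Higman bound, with few exceptions, but in general do not decide
whether $\deg g=p^a$ when $a>1$. Exceptional groups of BN-pair rank at most $2$ are
treated in \cite{TZ2}, and elements of order $p=\ell$ of alternating groups in
\cite{KZ}. For elements of prime order of primitive complex linear groups see
\cite{Ro,Z2}.

To reach arbitrary groups one needs the exact degree when Sylow $p$-subgroups are not
cyclic, the remaining exceptional groups (left in \cite{TZ3} to a future paper), and
outer automorphisms. The next theorem provides all three.

\begin{theorema}\label{C}
Let $p\geq5$, and let $L$ be a universal quasisimple group of Lie type in
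characteristic $r\neq p,\ell$, with $L/Z(L)\notin\EC_p$. Let $\al$ be an automorphism of
$L$ of $p$-power order $m$. Suppose that $L$ acts non-trivially on $V$ and that
$g\in\GL(V)$ induces $\al$. Then one of the following holds.
\begin{enumerate}[\rm(i)]
\item $\deg g\geq m$.
\item $\al$ is conjugation by a generator of a cyclic Sylow $p$-subgroup of $L$, and
$\deg g\geq m-2$.
\item $L=\SU_n(q)$, $n\geq3$, $p=q+1$, and $\deg g\geq m-m/p$.
\end{enumerate}
\end{theorema}

Each of the infinite families in Theorem \ref{A} does give examples. For (b) take a
$p^a$-cycle on the deleted permutation module of $A_{p^a}$. For (c) and (d) take
suitable Weil modules, see \cite[Theorem 1.3]{TZ1}. The ratio $\deg g/p^a$ is preserved
on passing to a wreath product with a cyclic $p$-group. In particular,
$A_p\wr C_{p^{a-1}}$ attains the last bound of Theorem \ref{B}.

We do not determine which elements and modules are exceptional inside these families,
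and we claim nothing about the groups in $\EC_p$. The prime $p=2$ is not treated, and
$p=3$ only in Theorem \ref{B}. The proofs use the classification of finite simple
groups.

The chief new tool is Lemma \ref{lift}. It allows one to use an invariant subgroup on
which $g$ does not act faithfully, even if $\ell=p$. We combine it with the action on
unipotent radicals of extraspecial type, which was exploited in \cite{DZ} and
\cite[\S7]{TZ3}. The results of \cite{Z1,TZ1,TZ2,TZ3} form the base of the induction.

\medskip
{\it Notation.} Throughout, $p$ is an odd prime and modules are finite-dimensional over
$\FF$. We write $g|_W$ for the restriction of $g$ to an invariant subspace $W$. As
usual, $\SL_n^\ep$ is $\SL_n$ or $\SU_n$ according as $\ep=+$ or $-$, and similarly for
other types; $\ep$ is also read as $\pm1$. A universal group of Lie type is a group
$\GG^\F$, where $\GG$ is a simple, simply connected algebraic group and $\F$ is a
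Steinberg endomorphism.

Let $H\neq1$ be a perfect group and $\al$ an automorphism of $H$ of $p$-power order. We
denote by $d(H,\al)$ the least value of $\deg\al$ on an irreducible module for
$H\rtimes\lan\al\ran$ on which $H$ acts non-trivially. We say that $\al$ is {\it full}
on $H$ if $d(H,\al)=|\al|$. If $H$ is an $\al$-stable subgroup of a larger group, these
notions refer to the restriction of $\al$ to $H$.

\section{Preliminaries}

Three observations will be used without comment. Suppose that a perfect group $H$ acts
non-trivially on $V$ and $g\in\GL(V)$ induces $\al$. Then $H$ is non-trivial on some
composition factor for $\lan H,g\ran$, and $g^{|\al|}$ is scalar there. Hence
$\deg g\geq d(H,\al)$. Next, an automorphism which is full on a covering group of $H$ is
full on $H$. Finally, if $V=W\oplus gW\oplus\dots\oplus g^{k-1}W$ and $g^kW=W$, then the
minimal polynomial of $g$ is $f(X^k)$, where $f$ is that of $g^k|_W$.

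\begin{theo}\label{hhs}
{\rm(Hall--Higman, Shult; see \cite{HH}, \cite{Sh}, \cite[Ch.~IX, \S\S2, 3]{HuB})}
Let $R\leq\GL(V)$ be a finite $r$-group, $r\neq p,\ell$, and let $g\in\GL(V)$ induce on
$R$ an automorphism of $p$-power order $m$.
\begin{enumerate}[\rm(i)]
\item If $\deg g<m$, then $r=2$, $R$ is non-abelian, $p$ is a Fermat prime and
$\deg g\geq m-m/p$.
\item If moreover $R$ is extraspecial, then $\deg g=m-1=2^f$ for some $f$, and
$[R/Z(R),g]$ is an irreducible $\lan g\ran$-module of order $2^{2f}$.
\end{enumerate}
\end{theo}

Recall also that $p^a=2^f+1$ with $p\geq5$ forces $a=1$ \cite[Lemma IX.2.7]{HuB}. Most of
the next lemma is contained in \cite[Lemma 2.12]{TZ1}.

\begin{lemma}\label{ten}
Let $m$ be a power of $p$, and let $x_1,x_2$ be linear maps with $x_i^m=1$ and
$\deg x_i=d_i$. If $d_1+d_2>m$, then $\deg(x_1\otimes x_2)=m$. If $m=p$, then
$\deg(x_1\otimes x_2)\geq\min(p,d_1+d_2-1)$.
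\end{lemma}

\begin{proof}
For $\ell\neq p$ use the pigeonhole principle and the Cauchy--Davenport theorem. For
$\ell=p$ the tensor product contains the module $\FF[Y_1,Y_2]/(Y_1^{d_1},Y_2^{d_2})$, on
which $x_1\otimes x_2$ acts as $(1+Y_1)(1+Y_2)$. The lowest homogeneous component of
$(x_1\otimes x_2-1)^b$ is $(Y_1+Y_2)^b$. If $b=m-1$ or $b<p$, all binomial coefficients
$\binom bi$ are prime to $p$, so this component is non-zero when $b\leq d_1+d_2-2$.
\end{proof}

For a power $m$ of $p$ and an integer $d\geq1$ we consider the condition
\begin{equation}\label{big}
p\geq5,\quad\text{and either }d\geq m-2,\text{ or }m=p\text{ and }d\geq3.
\end{equation}
By Lemma \ref{ten}, it implies that a tensor product of at least $p-2$ maps $x_i$ with
$x_i^m=1$ and $\deg x_i\geq d$ has degree $m$.

\begin{lemma}\label{tind}
Let $m$ and $n>1$ be powers of $p$, $\dim W\geq2$, and $x\in\GL(W)$ with $x^m=1$ and
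$\deg x=d$. Define $\tau\in\GL(W^{\otimes n})$ by
$\tau(w_1\otimes\dots\otimes w_n)=xw_n\otimes w_1\otimes\dots\otimes w_{n-1}$. Then
$\deg\tau\geq nd$. If \eqref{big} holds, then $\deg\tau=nm$.
\end{lemma}

\begin{proof}
Suppose first that $W$ has a basis of eigenvectors for $x$. A tensor product of basis
vectors with different entries in positions $1$ and $1+n/p$ spans a line whose
$\tau$-orbit has length $n$. So $X^n-\xi$ divides the minimal polynomial of $\tau$, where
$\xi$ is the eigenvalue of $\tau^n=x^{\otimes n}$ on this line. The other $n-2$ entries
are arbitrary. Hence $\xi$ takes at least $d$ values, and all $m$ values under
\eqref{big}.

Otherwise $\ell=p$ and $d\geq2$. We may assume that
$W^{\otimes n}=\FF[Y_1,\dots,Y_n]/(Y_1^d,\dots,Y_n^d)$, with $\tau$ permuting the
variables cyclically and then multiplying by $1+Y_1$. Set $s_i=\sum_jY_j^i$. The element
$$(\tau-1)^{nb-1}Y_1^i=(\tau^n-1)^{b-1}(1+\tau+\dots+\tau^{n-1})Y_1^i$$
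has lowest homogeneous component $s_1^{b-1}s_i$. So $\deg\tau\geq nb$ if this is non-zero
for some $i$. That happens in each of the following cases.

(1) $b=d$ is not a power of $p$. Then $s_1^d\neq0$, as $p\nmid\binom dt$ for some
$0<t<d$.

(2) $b>1$ is a power of $p$ and $b+3\leq2d$. Then $(Y_1Y_2)^{(b+1)/2}$ has coefficient
$\pm2$ in $s_1^{b-1}s_2$.

(3) $b=p$ and $d\geq3$. Then $Y_1^2Y_2\cdots Y_p$ has coefficient $(p-1)!$ in
$s_1^{p-1}s_2$.

\noindent
Cases (1) and (2) cover $b=d$. Under \eqref{big}, cases (2) and (3) cover $b=m$.
\end{proof}

\begin{lemma}\label{orb}
Let $H=H_1\cdots H_k$ be a central product of quasisimple groups which are permuted
transitively by an automorphism $\al$ of $p$-power order $km$. Set $d=d(H_1,\al^k)$.
\begin{enumerate}[\rm(i)]
\item $d(H,\al)\geq kd$.
\item Suppose that $k>1$ and \eqref{big} holds. Let $V$ be a module for
$H\rtimes\lan\al\ran$ with an $H$-composition factor that is non-trivial on at least
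$k-1$ of the $H_i$. Then $\deg\al=km$ on $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\al H_i=H_{i+1}$ and that $V$ is irreducible, with a non-trivial
$H$-constituent $U=U_1\otimes\dots\otimes U_k$. Let $\lan\al^j\ran$, $j\mid km$, be the
stabilizer of the isomorphism class of $U$. By Clifford theory, $V$ is induced from an
extension of $U$, so $\deg\al=j\deg(\al^j|_U)$.

Suppose that $k\mid j$. Then $\al^j|_U=x_1\otimes\dots\otimes x_k$, and each $x_i^{km/j}$
is scalar. If $U_i$ is non-trivial, induction to $H_i\rtimes\lan\al^k\ran$ shows that
$(j/k)\deg x_i\geq d$. So $\deg\al\geq kd$. Under \eqref{big} the same inequality gives
$\deg x_i=km/j$ if $j>k$, while for $j=k$ assertion (ii) follows from Lemma \ref{ten}.

Suppose that $k=jn$ with $n>1$, and set $W=U_1\otimes\dots\otimes U_j$. By Schur's lemma
we can identify $U$ with $W^{\otimes n}$ so that $\al^j$ is a scalar multiple of the map
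$\tau$ of Lemma \ref{tind}, where $x$ induces $\al^k$ on $H_1\cdots H_j$. As
$\deg x\geq d$, that lemma gives both assertions.
\end{proof}

The construction of the element $u$ in the next proof is a variant of Th\'evenaz's
lifting of regular orbits of idempotents \cite{Th}.

\begin{lemma}\label{lift}
Let $H\leq\GL(V)$ be a finite perfect group, and let $g\in\GL(V)$ induce on $H$ a full
automorphism of order $k$. Then $\deg g\geq k\deg\bigl(g^k|_{[V,H]}\bigr)$.
\end{lemma}

\begin{proof}
Let $R$ be the algebra generated by $H$ and $g$. The element $z=g^k$ is central in $R$.
Let $U$ be a simple $R$-module. If $H$ acts non-trivially on $U$, there is $v\in U$ such
that $v,gv,\dots,g^{k-1}v$ are linearly independent. Choose a projection $e_U$ of $U$
onto $\FF v$ which kills $gv,\dots,g^{k-1}v$. If $H$ acts trivially, set $e_U=0$. Lift
$(e_U)_U\in R/J(R)$ to an idempotent $e\in R$. Then $eg^ie\in J(R)$ whenever $k\nmid i$.

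The matrix $(eg^{j-i}e)_{0\leq i,j<k}$ over $eRe$ is congruent to the identity modulo
the radical, and so is invertible. Let $(r_i)$ be row $0$ of its inverse, and set
$u=\sum_ir_ig^{-i}$. Then $ue=e$ and $ug^je=0$ for $0<j<k$. As $z$ is central,
$ug^je=0$ whenever $k\nmid j$.

Write the minimal polynomial of $g$ as $f(X)=\sum_{j=0}^{k-1}X^jf_j(X^k)$. Then
$$0=ug^{-j}f(g)e=f_j(z)e,$$
so every $f_j(z)$ annihilates $ReV$. The perfect group $H$ is trivial on all composition
factors of $V/ReV$, hence on $V/ReV$ itself. So every $f_j(z)$ annihilates $[V,H]$, and
the result follows.
\end{proof}

\begin{lemma}\label{frob}
Let $t\in\GL(V)$ be an $s$-element, where $s\neq p$ is a prime. Let a $p$-element
$g\in\GL(V)$ induce on $\lan t\ran$ an automorphism of order $k>1$, and suppose that
$W=(t-1)^{k-1}V\neq0$. Then $\deg g\geq k\deg(g^k|_W)$.
\end{lemma}

\begin{proof}
If $\ell\neq s$, then $W$ is the sum of the non-trivial eigenspaces of $t$, and $g$
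permutes these in orbits of length $k$. If $\ell=s$, the radical of $\FF\lan t\ran$ has a
generator $u$ with $gug^{-1}=\theta u$, where $\theta\in\FF^\times$ has order $k$. For an
eigenvalue $\xi$ of $g^k$ on $W=u^{k-1}V$, choose an eigenvector $v$ of $g$ with
$g^kv=\xi v$ and $u^{k-1}v\neq0$. The vectors $u^iv$, $0\leq i<k$, afford all $k$th roots
of $\xi$.
\end{proof}

We now collect the known results on groups of Lie type that we need.

\begin{theo}\label{known}
Let $L$ be a universal quasisimple group of Lie type in characteristic $r\neq p,\ell$,
such that $L/Z(L)$ has no exceptional Schur multiplier. Let $U$ be a non-trivial
irreducible $L$-module and $x\in L$ a $p$-element. In {\rm(i)--(iv)} assume $p\geq5$.
\begin{enumerate}[\rm(i)]
\item If Sylow $p$-subgroups of $L$ are cyclic, then $\deg(x|_U)\geq|x|-2$. If equality
holds and $|x|=p$, then $L=\SL_n(q)$ and $p=(q^n-1)/(q-1)$.
\item Let $L=\SL_2(q)$ and $\deg(x|_U)<|x|$. Then either $q$ is even and $|x|=q+1$, or
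$|x|=(q+1)/2$ and $\dim U=(q-1)/2$. In the latter case, if $\ell\neq p$, the eigenvalues
of $x$ are all $|x|$th roots of unity other than $1$.
\item Let $L$ be classical with non-cyclic Sylow $p$-subgroups, and let $\al$ be an
inner-diagonal automorphism of order $p$. Then $\al$ is full, or $L=\SU_n(q)$, $p=q+1$
and $d(L,\al)=p-1$.
\item If $L$ is $G_2(q)$, ${}^3D_4(q)$ or ${}^2F_4(q)$ and has non-cyclic Sylow
$p$-subgroups, then $\deg(x|_U)=|x|$.
\item If $L=\SU_n(2)$ and $\al$ is an automorphism of $3$-power order, then
$d(L,\al)\geq2|\al|/3$.
\end{enumerate}
\end{theo}

\begin{proof}
Part (ii), and (i) for $\SL_2(q)$, are \cite[Lemma 3.3]{TZ1}. The rest of (i) is the
first main theorem of \cite{TZ3} for $\ell\neq p$, and \cite[Theorem 1.1]{Z1} for
$\ell=p$. Parts (iii) and (v) are special cases of \cite[Theorem 1.3]{TZ1}, and (iv) is
contained in \cite[Theorem 1.1]{TZ2}.
\end{proof}

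\section{Automorphisms and long root subgroups}

From now until the end of Section \ref{exc}, $p\geq5$ and $L=\GG^\F$ is a universal
quasisimple group of Lie type over $\FF_q$, in characteristic $r\neq p,\ell$. Further,
$\al$ is an automorphism of $L$ of $p$-power order $m$, and $k$ is its order modulo
inner-diagonal automorphisms. We let $V$ be an irreducible module for
$L\rtimes\lan\al\ran$ on which $L$ acts non-trivially.

We describe $\al$ in the manner of Shintani descent. As $p\geq5$, no graph automorphism
is involved \cite[\S2.5]{GLS}. After replacing $\al$ by another generator of
$\lan\al\ran$, it is therefore the restriction of $\si=\ad(x)\circ\si_1$, where
$x\in\GG_{\ad}^\F$ and $\si_1$ is a Steinberg endomorphism with $\si_1^k=\F$. By Lang's
theorem $\si$ is conjugate to $\si_1$. So $\GG^\si$ has the same type as $L$, with
$q_0=q^{1/k}$ in place of $q$; note that $q_0\equiv q\pmod p$. We have
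\begin{equation}\label{shin}
\si^k=\ad(y)\circ\F,\qquad y\in\GG_{\ad}^{\si},\qquad\al^k=\ad(y),\qquad m=k|y|.
\end{equation}
Let $\HB$ be a $\si$-stable connected semisimple subgroup on which $y$ induces an inner
automorphism, of order $m'$ say. Then $\HB$ is $\F$-stable and
$\HB^\F\cong\HB^{\si^k}$. The restriction of $\al$ to $\HB^\F$ has order $km'$, and in all
our applications it is inner-diagonal only if $k=1$.

The unipotent radical $Q$ of a proper parabolic subgroup of $L$ satisfies
$C_{\mathrm{Aut}(L)}(Q)=Z(Q)$ \cite[Corollary 3.1.4]{GLS}. A non-regular semisimple
element centralizes a non-trivial unipotent element, and so lies in a proper parabolic
subgroup by the Borel--Tits theorem. Thus Theorem \ref{hhs} gives the following.

\begin{lemma}\label{par}
Suppose that $r\neq2$ or that $p$ is not a Fermat prime. If $\al$ is conjugation by a
non-regular $p$-element of $L$, then $\al$ is full.\hfill$\Box$
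\end{lemma}

For the rest of this section, $L$ is a classical group other than $\SL_2(q)$, or $\GG$
has type $E_6$, $E_7$ or $E_8$. We view $\Spin_{2n+1}(q)$ with $q$ even as $\Sp_{2n}(q)$.
Let $Z$ be a long root subgroup of $L$ (of order $q$), and set $Q=O_r(N_L(Z))$. If
$L=\Sp_{2n}(q)$ with $q$ even, then $Q$ is elementary abelian, and is a non-split
extension of $Z$ by the natural module for $\Sp_{2n-2}(q)$. In all other cases $Z(Q)=Z$,
and $Q/Z_0$ is extraspecial for every maximal subgroup $Z_0$ of $Z$. See
\cite[\S\S3, 4]{CKS}.

\begin{lemma}\label{root}
Let $W$ be any module on which $L$ acts non-trivially.
\begin{enumerate}[\rm(i)]
\item The kernel of $C_L(Z)$ on $[W,Z]$ lies in $Z(L)$.
\item Let $H_1,H_2$ be commuting non-trivial perfect subgroups of $L$ with $Z\leq H_2$.
Then $H_2$ acts non-trivially on $[W,H_1]$. So some composition factor of $W$ for
$H_1H_2$ is non-trivial on both $H_1$ and $H_2$.
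\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be the kernel in (i). As $W=[W,Z]\oplus C_W(Z)$, we have $K\cap Z=1$. Since
$K\cap Q$ is normal in $C_L(Z)$, the above description of $Q$ gives $K\cap Q=1$. Hence
$K\leq C_L(Q)=Z(Q)\times Z(L)$, and (i) follows.

Let $I_i$ be the augmentation ideal of $\FF H_i$. By (i), $I_2I_1W=I_1I_2W\neq0$. As
$I_i^2=I_i$, the product $I_1I_2$ cannot annihilate all composition factors.
\end{proof}

By a {\it long root $\SL_2(q)$} we mean a subgroup generated by two opposite long root
subgroups.

\begin{lemma}\label{cent}
Let $z\in\lan\al\ran$ centralize a long root $\SL_2(q)$ containing $Z$. Then $z$ has
degree $|z|$ on $[V,Z]$, or else $L=\SU_n(q)$, $|z|=p=q+1$ and the degree is $p-1$.
\end{lemma}

\begin{proof}
The automorphism $z$ is inner-diagonal, and $\lan z\ran$ acts faithfully on $Q$. By Lemma
\ref{root}, $Q$ acts faithfully on $[V,Z]$. Suppose that the degree is less than $|z|$.
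By Theorem \ref{hhs}(i), $r=2$ and $L$ is not symplectic. Now apply Theorem
\ref{hhs}(ii) to a non-trivial weight space of $Z$. We find that $|z|=p=2^f+1$, that the
degree is $p-1$, and that $X=[Q/Z,z]$ is irreducible of order $2^{2f}$. Let $e$ be the
order of $q$ modulo $p$; it is a power of $2$. Then $X$ has dimension $e$ over $\FF_q$,
and the non-trivial eigenvalues of $z$ on the $\FF_q$-space $Q/Z$ are distinct.

If $L=\SL_n(q)$, then $Q/Z$ is the sum of two dual modules, so $X$ is reducible. If
$L=\SU_n(q)$, then $X$ is an irreducible non-degenerate subspace of the unitary space
$Q/Z$. So its dimension $e/2$ over $\FF_{q^2}$ is odd. Thus $e=2$ and $p=q+1$.

If $\GG$ has type $D_n$, $n\geq4$, then $z$ acts on $Q/Z=\FF_q^2\otimes\FF_q^{2n-4}$ as
$z_1\otimes z_2$ with $z_1\in\SL_2(q)$. For $z_1=1$ the module $X$ is reducible. For
$z_1\neq1$ we have $e\leq2$, whereas $\dim X\geq2n-4$.

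If $\GG$ has type $E_6$, $E_7$ or $E_8$, then $e\leq8$. Here $z$ lies in a maximal torus
of a subgroup $A_5$, $D_6$ or $E_7$, and $Q/Z$ is a form of its minuscule module of
dimension $20$, $32$ or $56$. Choose a root $\beta$ of this subgroup with
$\beta(z)\neq1$. The weights contain $6$, $8$ or $12$ disjoint pairs
$\{\gamma,\gamma+\beta\}$. A pair which affords the eigenvalue $1$ also affords
$\beta(z)$ or $\beta(z)^{-1}$, so there are at most two such pairs. Hence
$\dim X\geq10$, a contradiction.
\end{proof}

\begin{propo}\label{key}
Suppose that $\al$ is full on some $\al$-stable quasisimple subgroup $H$ of $L$ which
contains a long root $\SL_2(q)$. Then $\al$ is full on $L$, or else $L=\SU_n(q)$,
$p=q+1$ and $d(L,\al)\geq m-m/p$.
\end{propo}

\begin{proof}
Let $\al$ have order $n$ on $H$. As $[V,H]\supseteq[V,Z]$, it suffices to apply Lemma
\ref{lift}, and then Lemma \ref{cent} with $z=\al^n$.
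\end{proof}

\section{Cyclic Sylow $p$-subgroups}

In this section Sylow $p$-subgroups of $L$ are cyclic, possibly trivial. Then
$p\nmid|Z(L)|$, and we regard the element $y$ of \eqref{shin} as a $p$-element of $L$.

\begin{propo}\label{field}
If $k>1$ and $(L,p)\neq({}^2B_2(32),5)$, then $\al$ is full.
\end{propo}

\begin{proof}
If $y=1$, then $\lan\al\ran$ acts faithfully on the centre of the unipotent radical of an
$\al$-stable Borel subgroup, and Theorem \ref{hhs} applies. So let $y\neq1$.

\smallskip
(a) We first construct a cyclic subgroup $A$ normalized by $\al$. Suppose that $L$ is not
a Suzuki or Ree group. Let $e$ be the order of $q_0$ modulo $p$, and let $\SB$ be a Sylow
$\Phi_e$-torus of $(\GG,\si)$ containing $y$. As $\F=\si^k$ on $\SB$ and $(k,e)=1$, it is
also a Sylow $\Phi_e$-torus of $(\GG,\F)$, and $|\SB^\F|=\Phi_e(q)$. By Zsigmondy's
theorem there is a prime $s$ modulo which $q_0$ has order $ek$. Then $q$ has order $e$
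modulo $s$, and $s\nmid|\SB^{\si^{k/p}}|$.

Let $P$ and $B$ be the Sylow $p$- and $s$-subgroups of $\SB^\F$. They are cyclic Sylow
subgroups of $L$, and all their non-identity elements have centralizer
$\MB=C_\GG(\SB)$ in $\GG$; see \cite[\S4.10]{GLS} and \cite[Ch.~13]{CE}. By the choice of
$s$, the automorphism $\al$ has order $k$ on $B$.

If $L$ is a Suzuki or Ree group, take $\SB=\MB=C_\GG(y)$. This is a maximal torus. The
Hall $\{2,3\}'$-subgroup of $\SB^\F$ is a cyclic Hall subgroup of $L$ whose non-identity
elements are regular. Set $u=q^{1/2p}\geq\sqrt2$. The fixed points of $\al^{k/p}$ have
index at least $((u^p-1)/(u+1))^2$ in $\SB^\F$. This exceeds $p$ unless $(q,p)=(32,5)$,
which is the excluded case. Now $\al^{k/p}$ acts on $\SB^\F$ with order $p$. So it
centralizes the Sylow $2$- and $3$-subgroups, which have rank at most $2$, and a subgroup
of index at most $p$ in the Sylow $p$-subgroup $P$. Hence $\al$ has order $k$ on a Sylow
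$s$-subgroup $B$ for some $s\neq2,3,p$.

In all cases set $A=P\times B$, $M=\MB^\F$ and $N=N_L(A)$. Then $A$ is a central Hall
subgroup of $M$, both $P$ and $B$ are trivial intersection subgroups of $L$ with
normalizer $N$, and $N/M$ acts fixed-point-freely on $A$. In particular,
$|N/M|\leq p-1$. Also $s\geq2k+1$. The index $|\SB^\F:\SB^\si|$ is, up to sign, the
determinant of $1+\si+\dots+\si^{k-1}$ on the cocharacter group of $\SB$. It is divisible
by $p$, because $\si$ has eigenvalue $1$ modulo $p$. So $|P|\geq p|y|$.

\smallskip
(b) Let $U$ be an irreducible $L$-submodule of $V$. We claim that all linear characters
of $A_{\ell'}$ occur in $U$ with the same multiplicity $c$, except for those in a set
$O$ with $|O|\leq p-1$, where $O=\{1\}$ or $1\notin O$. The argument follows
\cite[\S4]{TZ1} and \cite[\S3]{TZ3}.

Let $\chi$ be an ordinary irreducible character of $L$ and $1\neq b\in A$. By
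\cite[Corollary 7.6]{DL},
$$\chi(b)=\sum_{\TB,\theta}c_{\TB}\,\lan\chi,R_{\TB}(\theta)\ran\,\theta(b),$$
where $\TB$ runs over the $\F$-stable maximal tori of $\MB$, $\theta$ runs over the
linear characters of $\TB^\F$, and $c_\TB$ does not depend on $b$. The Brauer character
of $U$ is a linear combination of the $\chi$ in one $\ell$-block. By \cite{BM}, the pairs
$(\TB,\theta)$ which contribute correspond to semisimple elements $t^*\in M^*$ whose
$\ell'$-parts are conjugate in the dual group $L^*$. The restriction of $\theta$ to $A$
is determined by the $\{p,s\}$-part of $t^*$, which lies in the central Hall
$\{p,s\}$-subgroup $A^*$ of $M^*$. This subgroup of $L^*$ has the same properties as $A$,
so a conjugacy class of $L^*$ contains at most $p-1$ of its elements. Thus, away from the
identity, the Brauer character of $U|_{A_{\ell'}}$ is a linear combination of the
characters in a set $O$ as required. The claim follows.

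By Theorem \ref{known}(i), at most two characters of $P$ are missing from $U$ if
$\ell\neq p$, and at most two characters of $B$ are missing if $\ell\neq s$. As
$|P|\geq p^2$, it follows that $c>0$ when $\ell\neq p$.

\smallskip
(c) Let $B=\lan t\ran$. By Lemma \ref{frob}, it suffices to show that $y$ has degree
$|y|$ on $(t-1)^{k-1}U$.

Suppose that $\ell\neq p,s$. Every character of $\lan y\ran$ has at least $s-1>|O|$
extensions to $A$ which are non-trivial on $B$. One of them occurs in $U$, and we are
done.

Suppose that $\ell\in\{p,s\}$. By the Green correspondence, $U|_N$ is the direct sum of a
projective module and a module $U_0$ which is zero or non-projective indecomposable. The
characters of $A_{\ell'}$ occurring in $U_0$ form a set $O_0$ which is empty or a single
$N$-orbit. For $\lam\notin O_0$ the weight space $U_\lam$ is free over $A_\ell$.

If $\ell=p$, then at least $s-3>p-1$ non-trivial characters of $B$ occur in $U$. So
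$[U,B]$ contains a non-zero free $P$-module, and again we are done.

Finally let $\ell=s$. As $k<s$, it suffices to extend each character $\xi$ of
$\lan y\ran$ to a character $\lam\notin O_0$ of $P$ which occurs in $U$. There are at
least $p\geq5$ extensions, and at most two are missing from $U$. If $\xi\neq1$ or
$|O_0|\leq1$, at most one extension lies in $O_0$, and $\lam$ exists.

So let $\xi=1$, and let $1\neq\mu\in O_0$. Then $(U_0)_\mu$ is a non-projective
indecomposable module for $M$, which is the direct product of $B$ and an $s'$-group. So
$|B|$ does not divide $\dim U_\mu$, whereas it divides $\dim U_\nu$ for every
$\nu\notin O_0$. Hence the non-trivial characters of $P$ do not all have the same
multiplicity, and $O\neq\{1\}$. By (b) the trivial character occurs in $U$, and we take
$\lam=1$.
\end{proof}

\begin{propo}\label{cyc}
Theorem {\rm\ref{C}} holds if Sylow $p$-subgroups of $L$ are cyclic.
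\end{propo}

\begin{proof}
By Proposition \ref{field} we may assume that $\al$ is conjugation by $x^j\neq1$, where
$x$ generates a Sylow $p$-subgroup and $j$ is a power of $p$. By Theorem
\ref{known}(i), $j\deg(x^j)\geq\deg x\geq jm-2$. So $\al$ is full unless $j=1$.
\end{proof}

\section{Classical groups}

In this section $L$ is $\SL_n^\ep(q)$ with $n\geq3$, $\Sp_{2n}(q)$ with $n\geq2$, or a
spin group of dimension at least $7$. We assume that $L/Z(L)\notin\EC_p$ and that Sylow
$p$-subgroups of $L$ are not cyclic. For their structure see \cite{We}.

\subsection{The case where $p$ divides $q-\ep$}

\begin{propo}\label{tor}
Theorem {\rm\ref{C}} holds if $p\mid(q-\ep)$ and $L$ is $\SL_n^\ep(q)$ or a spin group.
\end{propo}

\begin{proof}
The element $y$ is induced by a monomial $p$-element of a $\si$-stable group $\GL_w$,
$w\geq3$, on whose diagonal torus $\si$ acts by $t\mapsto t^{\ep q_0}$. Here $w=n$ for
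$\SL_n^\ep(q)$, and otherwise $\GL_w$ is a factor of a Levi subgroup of the orthogonal
group.

\smallskip
(a) Suppose that $y$ has an orbit of length $b>1$ on the coordinate lines. Let
$\HB=\SL_b$ be the corresponding subgroup and $\TB$ its diagonal torus. Then
$H=\HB^\F\cong\SL_b^\ep(q)$, and $\al$ has order $kb$ on $H$. By \eqref{shin}, $\TB^\F$ is
cyclic of order $(q^b-\ep)/(q-\ep)$, and $\al$ acts on it by $t\mapsto t^{\ep q_0}$.

Choose a prime $s$ modulo which $\ep q_0$ has order $kb$, and $t\in\TB^\F$ of order $s$.
Then $(t-1)^{kb-1}$ is non-zero on every non-trivial irreducible $H$-module. This is
clear for $\ell\neq s$. For $\ell=s$ it follows from Theorem \ref{known}(i), as
$s-2\geq kb$. By Lemma \ref{frob}, $\al$ is full on $H$, and Proposition \ref{key}
applies.

\smallskip
(b) Now let $y$ be diagonal. Choose a long root $\beta$, involving only the $w$
coordinates, such that $\beta(y)$ has order $|y|$. It defines an $\al$-stable long root
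subgroup $H\cong\SL_2(q)$ on which $\al$ has order $m$; we take $Z\leq H$. If $k>1$, then
$\al$ is full on $H$ by Proposition \ref{field}, and hence on $L$. If $k=1$ and $m=p$,
use Theorem \ref{known}(iii).

So let $k=1$ and $m\geq p^2$. In $L\rtimes\lan\al\ran$ write $\al=xg'$, where $x\in H$ has
order $m$ and $g'$ centralizes $H$. We may assume that $g'$ does not centralize $L$;
otherwise replace $\beta$ by a long root $\beta'$ with $\lan\beta',\beta^\vee\ran=1$.
Suppose that $\deg\al<m$ on $V$. By Theorem \ref{known}(ii), $q+1=2m$, and all
non-trivial composition factors of $V|_H$ have dimension $(q-1)/2$.

If $\ell\neq2$, the central involution of $H$ is then scalar on $[V,Z]$. As it does not
centralize $Q$, this contradicts Lemma \ref{root}(i). If $\ell=2$, the same lemma shows
that $g'$ has two distinct eigenvalues $\lam_1,\lam_2$ on $[V,Z]$. By Theorem
\ref{known}(ii), every $m$th root of unity other than $\lam_i$ is an eigenvalue of $\al$
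on the $\lam_i$-eigenspace of $g'$ in $V$. So $\deg\al=m$, a contradiction.
\end{proof}

\subsection{General case}

\begin{propo}\label{class}
In the cases not covered by Proposition {\rm\ref{tor}}, $\al$ is full.
\end{propo}

\begin{proof}
The natural module has a decomposition $N_0\oplus N_1\oplus\dots\oplus N_w$ with
$w\geq2$, orthogonal if there is a form, with the following properties. The isometry
group of $N_0$ is a $p'$-group. The spaces $N_1,\dots,N_w$ are isometric, and are minimal
subject to their isometry groups having order divisible by $p$. The stabilizer of the
decomposition contains a Sylow $p$-subgroup of the isometry group. By the Frattini
argument, we may assume that $\al$ is induced by a semilinear map which permutes
$N_1,\dots,N_w$.

Let $H_i$ be the derived group of the classical subgroup of $L$ attached to $N_i$. Under
our assumptions $H_i$ is quasisimple with cyclic Sylow $p$-subgroups, and the scalar
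isometries of $N_i$ form a $p'$-group. So $\lan\al\ran$ acts faithfully on
$H_1\cdots H_w$, and hence on the product $H_1\cdots H_b$ of the groups in some orbit.

\smallskip
(a) Suppose that $b>1$. We check \eqref{big} for $m_1=m/b$ and $d=d(H_1,\al^b)$. If
$H_1/Z(H_1)\notin\EC_p$, then $d\geq m_1-2$ by Proposition \ref{cyc}. Otherwise
$q\leq9$, $p\leq7$ and $m_1\leq p$. Moreover, a Sylow $p$-subgroup of $H_1$ lies in an
image of $\SL_2(4)$ or $\SL_3(2)$ if $r=2$, and of $\SL_2(9)$ or $\SU_3(3)$ if $r=3$. In
these groups an element of order $p$ has degree at least $3$ on every non-trivial
irreducible module in characteristic different from $r$. So \eqref{big} holds in all
cases.

For $0\leq j\leq b-2$ let $L_j$ be the classical subgroup attached to
$N_{j+1}\oplus\dots\oplus N_b$. It is quasisimple and contains long root subgroups. Set
$V_0=V$ and $V_j=[V_{j-1},H_j]$. By induction, Lemma \ref{root}(ii) applied to
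$H_jL_j\leq L_{j-1}$ shows that $L_j$ acts non-trivially on $V_j$. Hence
$V_{b-1}\neq0$, and some composition factor is non-trivial on each of
$H_1,\dots,H_{b-1}$. Now Lemma \ref{orb}(ii) gives $\deg\al=m$.

\smallskip
(b) Suppose that $b=1$. We may assume that $\al$ is not full on $H_1$. Then $k=1$ by
Proposition \ref{field}, and by Theorem \ref{known}(iii) we may assume $m\geq p^2$. In
particular $H_i/Z(H_i)\notin\EC_p$. Each $H_i$ contains a long root $\SL_2(q)$, unless
$H_i=\Spin_4^-(q)\cong\SL_2(q^2)$. In the latter case $q$ is odd, by Theorem
\ref{known}(ii).

If $\al$ centralizes $H_2$, it is full on $L$ by Proposition \ref{key} or Lemma
\ref{par}, respectively. Otherwise let $H'$ be the product of the groups in the orbit of
$H_2$. By Lemma \ref{orb}(i) and Theorem \ref{known}(i), $d(H',\al)\geq3$ and
$d(H_1,\al)\geq m-2$. Write $\al=xg'$ with $x\in H_1$ and $g'$ centralizing $H_1$. If some
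composition factor of $V$ for $H_1\cdot H'\lan g'\ran$ is non-trivial on both $H_1$ and
$H'$, then $\deg\al=m$ by Lemma \ref{ten}.

Such a factor exists by Lemma \ref{root}(ii), unless $H_i=\Spin_4^-(q)$. In that case,
suppose that $H_2$ is trivial on $[V,H_1]$. Let $J\leq H_1$ be the spin group of a
non-degenerate $3$-space in $N_1$, and $J'\geq H_2$ that of its orthogonal complement in
the natural module. The quasisimple group $J'$ acts on $[V,J]$, and does so trivially
because $H_2$ does. Since $J'$ contains a long root subgroup $Z$, the group $J$ is
trivial on $[V,Z]$. This contradicts Lemma \ref{root}(i).
\end{proof}

\section{Exceptional groups}\label{exc}

\begin{propo}\label{excep}
Let $L$ be of exceptional type, with $L/Z(L)\notin\EC_p$ and non-cyclic Sylow
$p$-subgroups. Then $\al$ is full.
\end{propo}

\begin{proof}
The subgroups used below can be found in \cite{LSS}, and the statements on Sylow
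subgroups follow by comparing orders. We regard $y$ as a $p$-element of $\GG^\si$.

\smallskip
(a) Let $L$ be $G_2(q)$, ${}^3D_4(q)$ or ${}^2F_4(q)$. By Theorem \ref{known}(iv) we may
assume that $k>1$. It then suffices to find an $\al$-stable classical or Suzuki subgroup
over $\FF_q$ on which $\al$ has order $m$. Indeed, $\al$ is full on it by the previous two
sections; the case $p=q+1$ cannot occur as $q\geq2^p$.

If $L$ is $G_2(q)$ or ${}^3D_4(q)$ and $p\mid(q-\ep)$, then $y$ lies in a subgroup
$\SL_3^\ep(q_0)$ of $\GG^\si$, and we obtain $\SL_3^\ep(q)$. If $L={}^3D_4(q)$ and
$p\mid(q^2+\ep q+1)$, then $y$ lies in a maximal torus on whose character group $\si$ acts
as $\ep q_0\omega$, where $1+\omega+\omega^2=0$. Choose a root $\beta$ such that
$\beta(y)$ has order $|y|$. The roots $\pm\omega^i\beta$ span a $\si$-stable subgroup of
type $A_2$, as required. If $L={}^2F_4(q)$, then $p\mid(q^4-1)$. So $y$ lies in a
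$\si$-stable subgroup $\HB$ of type $B_2B_2$, with $\HB^\F$ equal to $\Sp_4(q)$ or
${}^2B_2(q)\times{}^2B_2(q)$. One of the factors has the required property.

\smallskip
(b) For the other groups let $e$ be the order of $\ep q$ modulo $p$. Here $\ep$ is given
if $L=E_6^\ep(q)$. Otherwise we take $\ep=-$ exactly when the order of $q$ modulo $p$ is
twice an odd number. The values of $e$ giving non-cyclic Sylow $p$-subgroups are listed
in Table 1.

\begin{center}
Table 1: Subgroups normalized by $y$

\smallskip
\begin{tabular}{|c|l|l|}
\hline
$L$&$e$&$\HB$\\
\hline
$F_4(q)$&$1,4$&$D_4$\\
&$3$&${}^3D_4$\\
\hline
$E_6^\ep(q)$&$1,2,4$&$D_5^\ep$\\
&$6$&${}^3D_4$\\
&$3$&$A_2^\ep A_2^\ep A_2^\ep$\\
\hline
$E_7(q)$&$1$, with $p=7$&$A_7^\ep$\\
&$1,3,4$, otherwise&$E_6^\ep$\\
\hline
$E_8(q)$&$1,4,8$&$D_8$\\
&$3$&$E_6^\ep$\\
&$5$&$A_4^\ep A_4^\ep$\\
&$12$&${}^3D_4\,{}^3D_4$\\
\hline
\end{tabular}
\end{center}

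\smallskip
We claim that $y\in\HB\,C_\GG(\HB)^\circ$ for a $\si$-stable subsystem subgroup $\HB$ of
the type shown. Except when $L=E_8(q)$ and $p=5$, such a group contains a Sylow
$p$-subgroup of $\GG^\si$.

In the remaining case $e\in\{1,4\}$, and $y$ normalizes a Sylow torus $\TB$, which is a
maximal torus and lies in a subgroup $D_8$ as in the table. Let $w$ be the image of $y$
in the Weyl group. If $w=1$ we are done. If $w$ has type $A_4$, then $e=1$, every
subsystem is $\si$-stable, and $w$ lies in a reflection subgroup of type $D_8$. Otherwise
$w$ has type $2A_4$ and fixes no subtorus. Then $y$ is $\TB$-conjugate to a product of
two permutation matrices of order $5$ in a subgroup $A_4A_4$, so $y^5=1$. Hence $y$ is
$\GG^\si$-conjugate to an element of $\TB$, by \cite[Lemma 2.9(i)]{TZ2}. This proves the
claim.

\smallskip
(c) Set $H=O^{r'}(\HB^\F)$, and suppose first that $\HB$ is simple. Then $H$ has
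non-cyclic Sylow $p$-subgroups, $H/Z(H)\notin\EC_p$, and $H$ is not a unitary group with
$p=q+1$. By induction on the rank, $\al$ is full on $H$. If $L=F_4(q)$, then $\al$ has
order $m$ on $H$ and we are done. For the types $E_n$ apply Proposition \ref{key}.

In the three remaining rows $y\in H$ and $p\nmid|Z(H)|$. The quasisimple factors $H_i$ of
$H$ are $\al$-stable, contain long root subgroups and have cyclic Sylow $p$-subgroups.
We may assume that $\al$ has order $m$ on $H_1$, and by Proposition \ref{field} that
$k=1$. Since $e$ divides $p-1$ and is not a power of $2$, the prime $p$ is not a Fermat
prime. So, by Lemma \ref{par}, we may assume that $y$ is regular.

Then $y$ does not centralize $H_2$. Also $m$ is at least the Coxeter number of $\GG$, so
$m\geq12$; this rules out $H_i=\SL_3(2)$ and $\SL_3(4)$. By Theorem \ref{known}(i),
$d(H_1,\al)\geq m-2$ and $d(H_2,\al)\geq3$. The result now follows from Lemmas
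\ref{root}(ii) and \ref{ten}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{C}}]
Combine Propositions \ref{cyc}, \ref{tor}, \ref{class} and \ref{excep}.
\end{proof}

\section{Arbitrary finite groups}

Two more lemmas are needed for Theorem \ref{B}. We use the fact that, for $\ell=p$ and
$|\al|=m$,
\begin{equation}\label{root-of}
\deg\al>(m/p)\bigl(\deg(\al^{m/p})-1\bigr),
\end{equation}
which holds because $\al^{m/p}-1=(\al-1)^{m/p}$.

\begin{lemma}\label{alt}
Let $L=2\cdot A_n$, $n\geq9$, and let $\al$ be an automorphism of $p$-power order $m>1$.
Then $d(L,\al)\geq m-m/p$, unless $n=p$, or $n=p+1$ and $\ell\neq p$. If $n=p=\ell$, then
$d(L,\al)\geq p-2$.
\end{lemma}

\begin{proof}
Here $\al$ is conjugation by an element $x$ of order $m$; set $x_0=x^{m/p}$. Let $\ell=p$.
By \cite[Theorem 1.1]{KZ}, $x_0$ has degree $p$ on every non-trivial irreducible module,
with two exceptions. The degree may be $p-1$ if $x_0$ is a $3$-cycle or a $5$-cycle, and
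$p-2$ if $n=p$. In both cases $m=p$. Now use \eqref{root-of}.

Let $\ell\neq p$ and $n\geq p+2$. The image of $x_0$ in $A_n$ commutes with an odd
permutation. So $x_0$ is conjugate in $L$ to all its non-identity powers, and all
primitive $p$th roots of unity are its eigenvalues. Further, $x$ is conjugate to $x^{1+p}$
by an element of odd order. Hence all primitive $m$th roots of unity are eigenvalues
of $x$.
\end{proof}

\begin{lemma}\label{three}
Let $p=\ell=3$, and let $L$ be quasisimple, with $S=L/Z(L)$ neither of Lie type in
characteristic $3$ nor in $\EC_3$. Then $d(L,\al)\geq2m/3$ for every automorphism $\al$ of
$3$-power order $m$.
\end{lemma}

\begin{proof}
This is clear for $m\leq3$. By \eqref{root-of} we may assume that $\al^{m/3}$ has degree
$2$ on some module on which $L$ acts non-trivially. By Chermak's classification of
quadratic pairs \cite[Theorem A]{Ch}, $S$ is then of Lie type in characteristic $3$,
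alternating, isomorphic to $\PSU_n(2)$, or one of $\Omega_8^+(2)$, $G_2(4)$, $\Sp_6(2)$,
$\mathrm{Suz}$, $J_2$, $\mathrm{Co}_1$. The last six groups lie in $\EC_3$. So Lemma
\ref{alt} or Theorem \ref{known}(v) applies.
\end{proof}

\begin{proof}[Proof of Theorems {\rm\ref{A}} and {\rm\ref{B}}]
If $h$ centralized the generalized Fitting subgroup $F^*(G)$, it would lie in $O_p(G)$
and so be scalar. Hence $h$ fails to centralize a component of $G$, or a subgroup
$O_r(G)$ with $r\neq p,\ell$.

If $h$ does not centralize $O_r(G)$, then $g$ induces on it an automorphism of order
$p^a$. Theorem \ref{hhs}(i) gives statement (I) of Theorem \ref{A}, and also the bound
$\deg g\geq(p-1)p^{a-1}$.

Now suppose that $h$ does not centralize a component $L$. Let $k$ be the length of the
$\lan g\ran$-orbit of $L$, and let $\al$ be the automorphism of $L$ induced by $g^k$. Then
$g$ induces an automorphism of order $p^a$ on the product of the components in the
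orbit, so $\al$ has order $m=p^a/k$. By Lemma \ref{orb}(i),
\begin{equation}\label{red}
\frac{\deg g}{p^a}\geq\frac{d(L,\al)}{m}.
\end{equation}
The right-hand side is $1$ if $m=1$, so let $m>1$. We may replace $L$ by the universal
cover of $S=L/Z(L)$, as this does not increase $d(L,\al)$.

Let $p\geq5$, and suppose that $S$ satisfies none of (a), (b), (e) of Theorem \ref{A}.
The simple groups with exceptional multiplier, the sporadic groups and ${}^2F_4(2)'$ have
no outer automorphisms of order $p$. So, by the classification of finite simple groups,
$L$ is a group to which Theorem \ref{C} applies. If $\deg g<p^a$, then $\al$ is not full
by \eqref{red}, and we obtain (c) or (d). This proves Theorem \ref{A}.

For Theorem \ref{B} we bound the right-hand side of \eqref{red}. For $p=3$ use Lemma
\ref{three}, and for alternating $S$ use Lemma \ref{alt}. In the remaining cases Theorem
\ref{C} gives $d(L,\al)\geq m-m/p$, unless $m=p$, Sylow $p$-subgroups of $L$ are cyclic
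and $d(L,\al)=p-2$. By Theorem \ref{known}(i), in that case $S=\PSL_n(q)$ with
$p=(q^n-1)/(q-1)$, and $\deg g\geq(p-2)p^{a-1}$.
\end{proof}

\end{document}
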